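\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem*{xrem}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Diff}{\mathcal{D}}

\begin{document}

\title{Generic ergodicity of incompressible maps in Sobolev and H\"older spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The typical dynamics of a volume-preserving homeomorphism is studied when the distance between two maps takes their gradients into account. It is proved that, on every compact connected manifold of dimension at least two and for every $1\le p<\infty$, the generic element of the $W^{1,p}$ closure of the volume-preserving diffeomorphisms is ergodic. It is, moreover, weakly mixing, rigid and of rank one. The same holds in the $C^\alpha$ closure for every $\alpha<1$. This carries the theorems of Oxtoby \& Ulam and of Katok \& Stepin from the uniform topology to every Sobolev and H\"older exponent below the Lipschitz one. The result is deduced from a Sobolev version of Lax's theorem, which is false for $p=\infty$: after a perturbation that is small in $W^{1,p}$, any volume-preserving diffeomorphism permutes cyclically a family of small cubes that nearly fills the manifold. The cubes are treated as holes in an incompressible body, following a construction from the theory of cavitation, and are put in place with the flow of Dacorogna \& Moser. A lemma on products of matrices confines this operation to a set of small measure.
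\end{abstract}

\section{Introduction}

\subsection{Ergodicity and the size of a perturbation}

A volume-preserving map is ergodic when its time averages coincide almost everywhere with the space averages. Oxtoby \& Ulam \cite{OU41} proved that this is the typical behaviour of a volume-preserving homeomorphism of a compact connected manifold of dimension $d\ge2$, in the sense of Baire category for the uniform topology. Katok \& Stepin \cite{KS70} added that the typical homeomorphism is weakly mixing and has zero entropy. The book \cite{AP00} gives an account of the theory.

The situation changes when derivatives are taken into account. For very smooth diffeomorphisms, invariant tori persist under perturbation and ergodicity is not even dense (see \cite{Yoc92}). In the $C^1$ topology, Bonatti \& Crovisier \cite{BC04} proved that the generic map is transitive. Avila, Crovisier \& Wilkinson \cite{ACW16} proved that it is ergodic unless all of its Lyapunov exponents vanish.

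Between $C^0$ and $C^1$ lie the H\"older spaces and the Sobolev spaces $W^{1,p}$, in which the deformations of an incompressible solid are usually measured. Generic dynamics in these classes was studied by de Faria, Hazard \& Tresser \cite{FHT21}, who considered the topological entropy. The search for a Sobolev version of the theorem of Oxtoby \& Ulam is due to Azevedo, Azevedo, Bessa \& Torres. They showed in \cite{AABT19} that the Lusin-type theorem on which one of the classical proofs rests holds in $W^{1,p}$ for $p<d-1$ and fails for $p>d$. In \cite{AABT}, working in the closure of the Lipschitz homeomorphisms, they obtained generic ergodicity for $0<p<1$ and generic transitivity for $1\le p<d-1$. We know of no result giving generic ergodicity for any $p\ge1$, or for any H\"older exponent. The problem is thus:
\begin{center}
\emph{Is ergodicity still typical if perturbations must be small in $W^{1,p}$, $p\ge1$?}
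\end{center}
The answer obtained here is that
\begin{center}
\it in the $W^{1,p}$ closure of the volume-preserving diffeomorphisms the generic map is ergodic, for every finite $p$ and in every dimension $d\ge2$.
\end{center}
The precise statement is Theorem \ref{th:generic}. It covers all H\"older exponents $\alpha<1$ as well, and includes the conclusions of Katok \& Stepin.

\subsection{Cyclic permutations of small cubes}
\label{se:introLax}

Lax \cite{Lax71} observed that the marriage theorem allows one to approximate a volume-preserving map by a permutation of small cubes. Alpern \cite{Alp76} showed that the permutation can be taken to be cyclic. If a homeomorphism realizes that permutation on most of each cube, then most of its orbits are almost equidistributed, and generic ergodicity follows.

Such a perturbation is small in the uniform norm because the cubes are small, but \emph{its gradient does not become small when the mesh is refined}. Every cube has to recover its shape and to travel a distance comparable to its size. This changes the gradient by an amount of order one all over the manifold. Nor can the cubes be put in place only roughly, since the errors accumulate along a cycle whose length tends to infinity.

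Theorem \ref{th:Lax} states that \emph{an exact cyclic permutation can nevertheless be produced at an arbitrarily small cost in $W^{1,p}$}. The cubes are allowed to deform freely while they climb a tall Rokhlin tower, and are rearranged only outside it. During the climb they would normally suffer a huge distortion. To prevent this we rotate expanded directions onto directions that are about to be contracted, an idea of Ma\~n\'e developed by Bochi \cite{Boc02} and Bochi \& Viana \cite{BV05} in order to lower Lyapunov exponents. Subexponential growth is not enough for our purposes. We show that \emph{a number of rotations depending only on the dimension makes the final distortion bounded, whatever the height of the tower} (Lemma \ref{le:matrices}).

\subsection{Holes carried by an incompressible flow}

The way in which the cubes are rearranged comes from the work of Ca\~nulef-Aguilar \& Henao \cite{CH19} on the coalescence of voids in elastomers. In order to build an incompressible deformation with prescribed cavities, they
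\begin{itemize}
\item cut holes out of the body and define the map explicitly inside them;
\item complete the map in the perforated domain with the flow of Dacorogna \& Moser \cite{Mos65,DM90};
\item bound the gradient of the velocity in terms of the size and separation of the holes, and conclude with Gronwall's inequality.
\end{itemize}
The construction of the map is thereby reduced to a question about the positions of the holes.

We follow this scheme, with the cubes of Lax in the role of the holes. In \cite{CH19} the velocity solves Neumann problems on the whole body, and the constants depend on the ratio between the size of the body and the separation of the holes. Here that ratio tends to infinity, and some of the holes are much more distorted than the others. The Neumann problems are therefore replaced by a local formula. As a result, \emph{the gradient at a point is bounded in terms of the neighbouring holes only, independently of the total number of holes} (Theorem \ref{th:flow}).

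\section{Notation and preliminaries}

\subsection{General notation}

Throughout, $M$ is a compact connected smooth manifold of dimension $d\ge2$, with or without boundary, and $m$ is a probability measure with a smooth positive density. We regard $M$ as a domain in a closed submanifold $\widetilde M$ of a Euclidean space, and extend the density to $\widetilde M$. Norms of maps refer to this embedding, and $\dist$ is the geodesic distance.

We fix a finite atlas in whose charts $m$ is the Lebesgue measure. The charts are taken to be balls or half-balls and to be smooth up to their closures. We also fix finitely many disjoint open sets $O_l\subset M\setminus\partial M$, each relatively compact in a chart assigned to it, such that
$$S_0:=M\setminus\bigcup_lO_l$$
is contained in finitely many compact smooth hypersurfaces. Balls, rotations and Jacobian matrices in $O_l$ refer to its chart. A \emph{grid cube} of side $r$ is a subset of some $O_l$ which, in that chart, is a closed cube of the grid $r\mathbb Z^d$.

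\subsection{Function spaces}

Let $\Diff$ be the group of smooth diffeomorphisms of $M$ that preserve $m$. For $1\le p<\infty$, the distance
$$d_p(f,g):=\|f-g\|_\infty+\|f^{-1}-g^{-1}\|_\infty+\|Df-Dg\|_{L^p}+\|D(f^{-1})-D(g^{-1})\|_{L^p}$$
is complete on the set of $m$-preserving homeomorphisms that belong to $W^{1,p}$ together with their inverses. We denote by $\mathcal G^p$ the closure of $\Diff$ in that set. For $0<\alpha<1$, the space $\mathcal H^\alpha$ is defined in the same way from the distance $\|f-g\|_{C^\alpha}+\|f^{-1}-g^{-1}\|_{C^\alpha}$. A property is \emph{generic} if it holds on a countable intersection of open dense sets.

\subsection{Boxes and holes}

Let $Q:=[-\frac12,\frac12]^d$ and fix $\kappa\in(0,1)$.

\begin{defin}
A \emph{box} is a smooth embedding $\varphi:Q\to M\setminus\partial M$ with constant Jacobian. Its \emph{hole} is $\varphi(\kappa Q)$. It has \emph{distortion at most $K$ at scale $r$} if
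$$|D\varphi|+|D^2\varphi|\le Kr\qquad\text{and}\qquad|D\varphi\,e|\ge r/K\quad\text{for all unit vectors }e.$$
A \emph{packing} is a finite family of boxes of equal volume with disjoint interiors.
\end{defin}

\subsection{Ergodic properties}

An invertible measure-preserving map $u$ is \emph{weakly mixing} if the only eigenfunctions of $\xi\mapsto\xi\circ u$ in $L^2$ are the constants. It is \emph{rigid} if $u^{n_k}$ converges in measure to the identity for some $n_k\to\infty$. A \emph{tower} of height $N$ is a family of disjoint sets $B,u(B),\dots,u^{N-1}(B)$, called its levels. The map has \emph{rank one} if there is a sequence of towers such that every measurable set is a limit in measure of unions of their levels.

\subsection{Four classical results}
\label{se:classical}

\begin{enumerate}[(A)]
\item \emph{Rokhlin's lemma} (see \cite{AP00}). If the points of period at most $4N/\eta$ have measure less than $\eta/4$, there is a tower of height $N$ and of measure greater than $1-\eta/2$. (The usual lemma is applied to the aperiodic part, and the longer periodic orbits are cut into pieces of length $N$.)
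\item \emph{The lemma of Knaster, Kuratowski \& Mazurkiewicz} \cite{KKM29}. Suppose that a closed set is assigned to each vertex of a simplex, and that every face is covered by the sets assigned to its vertices. Then all the sets have a common point.
\item \emph{The theorem of Horn and Kostant} \cite{Hor54,Kos73}. If $y\in\R^d$ is in the convex hull of the permutations of $w\in\R^d$, there is a real upper triangular matrix with diagonal $(e^{y_1},\dots,e^{y_d})$ and singular values $e^{w_1},\dots,e^{w_d}$.
\item \emph{Integrality of circulations} (see \cite[Ch.\ 19]{Sch86}). Let $q$ be an integer and let $(a_{ij})$ be a nonnegative square matrix with $\sum_ja_{ij}=\sum_ja_{ji}\in[q-1,q]$ for each $i$. Then there is an integer matrix with the same properties that vanishes wherever $(a_{ij})$ does.
\end{enumerate}

\section{Rearrangements of holes}
\label{se:rearr}

\begin{defin}
\label{de:rearr}
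A \emph{rearrangement at scale $r$} consists of two packings $(\varphi_i)_{i\in I}$ and $(\psi_i)_{i\in I}$, by boxes of the same volume, and of numbers $K_i\ge1$ such that $\varphi_i$ and $\psi_i$ have distortion at most $K_i$ and
$$\dist(\varphi_i(0),\psi_i(0))\le K_ir.$$
The index $i$ is \emph{moving} if $\varphi_i\ne\psi_i$. We write $K:=\max_iK_i$.
\end{defin}

In this section the first family of holes is sent onto the second without regard to the volume of the material between them. Incompressibility is restored in Section \ref{se:flow}.

\subsection{Local bounds}

The letter $\Phi$ denotes an increasing function on $[1,\infty)$ that depends only on $M$, $m$ and $\kappa$. It will be enlarged a fixed number of times. We always assume that $r\le1/\Phi(K)$, and we set
\begin{equation}
\label{eq:Ix}
I(x):=\{i:\dist(x,\varphi_i(0))\le\Phi(K)r\},\qquad K(x):=\max\big(\{1\}\cup\{K_i:i\in I(x)\}\big).
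\end{equation}
A quantity attached to a point $x$ is \emph{controlled} if it is at most $\Phi(K(x))$. A quantity attached to an index $i$ is regarded as attached to $\varphi_i(0)$. Thus the global constant $K$ determines how far one has to look, but the bound involves only the $K_i$ found within that range.

A diffeomorphism $G$ of $M$, equal to the identity near $\partial M$, is \emph{controlled} if
$$r^{-1}\dist(G(x),x)+|DG(x)|+|DG(x)^{-1}|+r|D^2G(x)|$$
is controlled at every $x$. It is \emph{localized} if it is the identity near every $x$ for which $I(x)$ contains no moving index. A controlled map displaces points by at most $\Phi(K)r$. Hence, after enlarging $\Phi$, the inverse of a controlled map and the composition of two of them are controlled.

\subsection{Motion of the centres}

\begin{lem}
\label{le:centres}
There is a controlled and localized diffeomorphism $P$ such that $P(\varphi_i(0))=\psi_i(0)$ for all $i$.
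\end{lem}

\begin{proof}
Fix a smooth family $(t_y)_{y\in\frac12Q}$ of diffeomorphisms, compactly supported in the interior of $Q$, with $t_y(0)=y$. Put $b_i:=\psi_i(0)$.

\emph{Separating the starting points from the targets.} Every point of $\varphi_i(\frac12Q)$ is at distance at least $r/(4K_i)$ from the complement of $\varphi_i(Q)$, and the same holds for $\psi_i$. In particular, the $b_j$ near the box $\varphi_i$ are at mutual distances at least $sr$, with $1/s$ controlled. The set $\varphi_i(\frac12Q)$ is connected and has diameter at least $r/(4K_i)$. After decreasing $s$, it therefore contains a point at distance at least $sr$ from all the $b_j$. If $i$ is moving, we call this point $a_i$. Otherwise we put $a_i:=b_i$. Transplanting the maps $t_y$ to the moving boxes gives a controlled and localized $P_0$ with $P_0(\varphi_i(0))=a_i$.

Let $Y$ be the set of all the $a_i$ and $b_i$. Each point of $Y$ is at distance at least $sr$ from $\partial M$ and from the rest of $Y$, again with $1/s$ controlled.

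\emph{Moving one point.} Let $i$ be moving, and join $a_i$ to $b_i$ by a segment in a chart that contains them well inside. The segment has length at most $CK_ir$. Take $s\le1$, with $1/s$ controlled, such that in the chart the segment stays $sr$ away from the boundary and the points of $Y$ within distance $2r$ of it are $sr$ apart. Wherever the segment enters the ball of radius $sr/4$ around a point of $Y\setminus\{a_i,b_i\}$, replace it by an arc on the boundary of that ball. This is possible because $d\ge2$. Push $a_i$ along the resulting path with a controlled number of rescaled copies of the $t_y$, each supported within $sr/8$ of the path. We obtain a controlled diffeomorphism $P_i$, supported within $CK_ir$ of $b_i$, that sends $a_i$ to $b_i$ and fixes $Y\setminus\{a_i,b_i\}$.

\emph{Moving all the points.} Go through the moving indices in any order. Give to $i$ the least positive integer, its colour, not yet given to an index $j$ for which the supports of $P_i$ and $P_j$ meet. The number of such $j$ is controlled, since the $b_j$ are separated. Hence the colour of $i$ is controlled. Let $P$ consist in applying $P_0$, then all the $P_i$ of colour $1$, then those of colour $2$, and so on. For $j\ne i$ the map $P_j$ fixes $a_i$ and $b_i$, so $P(\varphi_i(0))=b_i$.

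There are at most $\Phi(K)$ colours. After enlarging $\Phi$, a point $x$ is therefore acted upon only by $P_0$ and by maps $P_i$ with $i\in I(x)$, at most one of each colour. The number of these maps is controlled at $x$, and the chain rule finishes the proof.
\end{proof}

\subsection{Recovery of the shapes}

The next argument is a quantitative form of the usual proof that two embedded disks are isotopic. Set $\kappa':=(1+\kappa)/2$.

\begin{lem}
\label{le:shapes}
There is a controlled and localized diffeomorphism $G$ such that
$$G\circ\varphi_i\circ\varrho_i=\psi_i\quad\text{on }\kappa'Q\qquad\text{for all }i,$$
where each $\varrho_i$ is the identity or the reflection of $Q$ in its first coordinate.
\end{lem}

\begin{proof}
The map $\gamma:=(P\circ\varphi_i\circ\varrho_i)^{-1}\circ\psi_i$ fixes $0$. It is defined, with controlled $C^2$ bounds for itself and its inverse, in a ball whose inverse radius is controlled. Choose $\varrho_i$ so that $A:=D\gamma(0)$ has positive determinant.

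Let $\zeta$ be a cut-off function supported in the interior of $Q$ and equal to $1$ on $\kappa'Q$. The map $A^{-1}\gamma$ is tangent to the identity at $0$, so
$$y\mapsto y+\zeta(y/\rho)\big(A^{-1}\gamma(y)-y\big)$$
is a diffeomorphism for some $\rho\le1$ with $1/\rho$ controlled. By polar decomposition, $A=e^{A_1}e^{A_2}$ with $|A_1|$ and $|A_2|$ controlled. Follow the above map by the time-one maps of the fields $\zeta(y)A_2y$ and $\zeta(y)A_1y$. The result is a diffeomorphism $\ell_i$, compactly supported in the interior of $Q$, which agrees with $\gamma$ near $0$. If $\gamma$ is the identity, we take $\ell_i$ to be the identity.

Let $L$ be $\psi_i\circ\ell_i\circ\psi_i^{-1}$ in each box $\psi_i(Q)$ and the identity elsewhere. It is controlled and localized, and
$$L\circ P\circ\varphi_i\circ\varrho_i=\psi_i\quad\text{on }\theta_iQ$$
for some $\theta_i\le1$ with $1/\theta_i$ controlled.

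Let $e_i$ be the flow of $-\zeta(y)y$ at time $\log(1/\theta_i)$, so that $e_i(y)=\theta_iy$ on $\kappa'Q$. Let $E_\varphi$ be $\varphi_i\circ e_i\circ\varphi_i^{-1}$ in each $\varphi_i(Q)$ and the identity elsewhere, and define $E_\psi$ analogously. Both maps are controlled, and they coincide away from the moving indices. Then $G:=E_\psi^{-1}\circ L\circ P\circ E_\varphi$ has the required properties.
\end{proof}

\section{Local estimates for the Dacorogna--Moser flow}
\label{se:flow}

\begin{thm}
\label{th:flow}
There is an increasing function $\Phi$, depending only on $M$, $m$ and $\kappa$, with the following property. For every rearrangement at a scale $r\le1/\Phi(K)$ there exists $h\in\Diff$, equal to the identity near $\partial M$, such that
$$h(\varphi_i(\kappa Q))=\psi_i(\kappa Q)\quad\text{for all }i\in I$$
and, with the notation \eqref{eq:Ix}, for every $x\in M$:
\begin{enumerate}[(i)]
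\item $\dist(h(x),x)\le\Phi(K)r$;
\item $|Dh(x)|\le\Phi(K(x))$;
\item $h$ is the identity near $x$ if $I(x)$ contains no moving index.
\end{enumerate}
\end{thm}

\begin{proof}
Let $G$ be given by Lemma \ref{le:shapes} and let $J>0$ be its Jacobian with respect to $m$. Then $J+J^{-1}+r|DJ|$ is controlled. Moreover, $J=1$ on each $\varphi_i(\kappa'Q)$, because $\varphi_i$ and $\psi_i$ have the same constant Jacobian.

\emph{A local solution of the divergence equation.} Let $\Pi$ be the nearest-point projection onto $\widetilde M$ and set $\Gamma(t,x):=\Pi((1-t)x+tG(x))$. After choosing an orientation near $x$, we may view $m$ as a $d$-form. The map $G$ preserves this orientation, being a composition of maps supported in small balls. By the homotopy formula,
$$\omega:=\int_0^1\iota_{\partial_t}\Gamma^*m\dd t\qquad\text{satisfies}\qquad\mathrm d\omega=G^*m-m.$$
The vector field $X$ defined by $\iota_Xm=\omega$ does not depend on the orientation, and $\div X=J-1$. The integrand is linear in $G(x)-x$ and otherwise involves only $G$ and $DG$. Hence $X$ vanishes wherever $G(x)=x$, and
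\begin{equation}
\label{eq:X}
r^{-1}|X|+|DX|\quad\text{is controlled.}
\end{equation}

\emph{Excision of the holes.} The form $\omega_i:=\varphi_i^*\omega$ is closed on $\kappa'Q$. Poincar\'e's formula gives a smooth form $\beta_i$ on $\kappa'Q$, depending linearly on $\omega_i$, with $\mathrm d\beta_i=\omega_i$ and $\|\beta_i\|_{C^1}\le C\|\omega_i\|_{C^1}$. Let $\chi$ be a cut-off function supported in the interior of $\kappa'Q$ and equal to $1$ on $\kappa Q$. In each box, replace $\omega_i$ by
$$\omega_i-\mathrm d(\chi\beta_i)=(1-\chi)\omega_i-\mathrm d\chi\wedge\beta_i.$$
The new field $X$ still satisfies $\div X=J-1$ and \eqref{eq:X}. It vanishes on all the holes $\varphi_i(\kappa Q)$, near $\partial M$, and away from the moving indices.

\emph{The flow.} For $0\le t\le1$ put $J_t:=1-t+tJ$ and $v_t:=-X/J_t$, and let $\Theta_t$ be the flow of $v_t$. Since $\partial_tJ_t+\div(J_tv_t)=0$, we have $\Theta_t^*(J_tm)=m$. Therefore $h:=G\circ\Theta_1$ preserves $m$. It coincides with $G$ on the holes, and it satisfies (iii).

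By \eqref{eq:X} and the bounds on $J$, the quantity $r^{-1}|v_t|+|Dv_t|$ is controlled. In particular, the trajectory of $x$ stays within $\Phi(K)r$ of $x$, which gives (i). Gronwall's inequality along that trajectory yields
$$|D\Theta_1(x)|\le C\exp\int_0^1|Dv_t|(\Theta_t(x))\dd t,$$
and (ii) follows after a last enlargement of $\Phi$.
\end{proof}

\section{Towers of bounded distortion}

\subsection{Products of matrices}

Here $\|\cdot\|$ is the operator norm.

\begin{lem}
\label{le:matrices}
There is an integer $\nu=\nu(d)$, and for every $L>1$ a constant $C_0=C_0(d,L)$, with the following property. Let $N\ge1$ and let $A_1,\dots,A_N$ be matrices with $|\det A_k|=1$ and $\|A_k^{\pm1}\|\le L$. Then there are $R_1,\dots,R_{N-1}\in SO(d)$, at most $\nu$ of which differ from the identity, such that
$$\|A_NR_{N-1}A_{N-1}\cdots R_1A_1\|\le C_0.$$
\end{lem}

\begin{proof}
Let $V:=\{w\in\R^d:\sum w_k=0\}$. For $|\det A|=1$, let $w(A)\in V$ be the vector of the logarithms of the singular values of $A$, in decreasing order. For $w\in V$ we write $e^w$ for the diagonal matrix with entries $e^{w_k}$.

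If $w\in V\setminus\{0\}$, its permutations $\pi w$ span $V$ and add up to zero. By compactness, there is $c=c(d)\in(0,1]$ such that
\begin{equation}
\label{eq:c}
\max_\pi z\cdot\pi w\ge c|z||w|\qquad\text{for all }z,w\in V.
\end{equation}
In particular, the convex hull of the $\pi w$ contains the ball of $V$ of radius $c|w|$ centred at $0$. Put $n_1:=\lceil12/c^2\rceil$, let $\lambda\in V$ satisfy $\lambda_k-\lambda_{k+1}=n_1+6/c$ for all $k<d$, and set
$$n_2:=\lceil4|\lambda|/c\rceil,\qquad\nu:=n_1+2n_2.$$

\emph{Division into blocks of comparable size.} For integers $0\le s\le t\le N$ let $\delta(s,t):=|w(A_t\cdots A_{s+1})|$. This number changes by at most $b:=\sqrt d\log L$ when $s$ or $t$ changes by one. Extend $\delta$ to real $s\le t$ by affine interpolation on the triangles obtained by cutting the unit squares parallel to the diagonal. The extension is continuous and nonnegative, and $\delta(s,s)=0$.

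The partitions $0=s_0\le\dots\le s_\nu=N$ form a simplex, whose $i$-th vertex is the partition in which the $i$-th interval is all of $[0,N]$. Assign to this vertex the set where $\delta(s_{i-1},s_i)=\max_j\delta(s_{j-1},s_j)$. By (B) in Section \ref{se:classical}, there is a partition for which all the $\delta(s_{i-1},s_i)$ have the same value $a_0$. Rounding the $s_i$ down, we write
$$A_N\cdots A_1=G_\nu\cdots G_1,\qquad\big||w(G_i)|-a_0\big|\le2b.$$
If $a_0\le6b$, the product has norm at most $e^{8b\nu}$ and no rotation is needed. Otherwise, with $a:=a_0+2b$ and $w^i:=w(G_i)$,
$$a/2\le|w^i|\le a\qquad\text{for all }i.$$

\emph{The first and the last $n_2$ blocks.} Given $z\in V$ and $i$, inequality \eqref{eq:c} provides $\pi$ with
$$|z+\pi w^i|^2\le|z|^2-2c|z||w^i|+|w^i|^2.$$
If $|z|\ge2a/c$, this gives $|z+\pi w^i|\le|z|-ca/4$. If $|z|<2a/c$, then $|z+\pi w^i|\le3a/c$. Start from $z=-a\lambda$ for the first $n_2$ blocks and from $z=a\lambda$ for the last $n_2$. We obtain permutations $\pi_i$ such that
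$$v:=\sum_{i\le n_2}\pi_iw^i,\qquad v':=\sum_{i>n_1+n_2}\pi_iw^i$$
satisfy $|v-a\lambda|\le3a/c$ and $|v'+a\lambda|\le3a/c$.

\emph{The $n_1$ blocks in the middle.} The vector $y:=-(v+v')/n_1$ has norm at most $ca/2\le c|w^i|$. By (C), each middle block has the same singular values as an upper triangular matrix with diagonal $e^y$. The product $U$ of these $n_1$ matrices is upper triangular, has diagonal $e^{-v-v'}$, and satisfies $\|U\|\le e^{n_1a}$. For $k<l$ we have
$$v'_k+v_l\le-a(\lambda_k-\lambda_l)+6a/c\le-n_1a.$$
Hence all the entries of $e^{v'}Ue^v$ have absolute value at most $1$, and its norm is at most $d$.

\emph{Conclusion.} The matrix $e^{v'}Ue^v$ is a product of $\nu$ factors. The $i$-th factor has the singular values of $G_i$, so it equals $OG_iO'$ with $O$ and $O'$ orthogonal. Consequently, orthogonal matrices can be inserted between the $G_i$ so that the product has norm at most $d$.

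Suppose that one of them, $R$, has determinant $-1$. Let $O\Sigma O'$ be a singular value decomposition of the product to its right, and let $\varrho$ be a diagonal reflection. Replacing $R$ by $RO\varrho O^{-1}\in SO(d)$ multiplies the whole product on the right by the orthogonal matrix $O'^{-1}\varrho O'$, and does not change its norm.
\end{proof}

\subsection{Removal of short periods}

The following fact is standard. A proof is included because $M$ may have a boundary.

\begin{lem}
\label{le:periods}
Let $f\in\Diff$, $n\ge0$ and $\eta>0$. There is $f_0\in\Diff$, arbitrarily $C^1$-close to $f$ and equal to $f$ near $\partial M$, whose points of period at most $n$ have measure less than $\eta$.
\end{lem}

\begin{proof}
There is nothing to prove for $n=0$. By induction, we may assume that there is a compact set $X$, with $m(X)>1-\eta$, containing no point of period less than $n$. Take finitely many disjoint small closed balls $B_j\subset M\setminus S_0$ with $m(X\cap\bigcup B_j)>1-\eta$. For $s=(s_j)$, let $T_s\in\Diff$ be the identity outside the balls, and let it rotate each concentric sphere of $B_j$, in a fixed plane, by the angle $s_j\zeta_j$. Here $\zeta_j\le1$ is a smooth radial function, positive exactly in the interior of $B_j$.

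If the balls are small enough, then for $x\in X\cap B_j$ and all $s$ the points $(f\circ T_s)^k(x)$, $1\le k<n$, lie outside $B_j$. Thus $(f\circ T_s)^n(x)$ depends on $s_j$ only through the first step. For almost every such $x$ it is an injective function of $s_j\in(0,1)$. By Fubini's theorem, for almost every small $s$, almost no point of $X\cap\bigcup B_j$ has period at most $n$ under $f_0:=f\circ T_s$.
\end{proof}

\subsection{The tower}

\begin{proposition}
\label{pr:tower}
Let $f\in\Diff$ and $0<\eta<1$. There are constants $C_1(f)$ and $C_2(f,\eta)$ such that, for every $N\ge2$, one can find $f_0,F\in\Diff$, equal to $f$ near $\partial M$, and compact sets $W$ and $B$ with the following properties.
\begin{enumerate}[(i)]
\item $\|f_0-f\|_{C^1}+\|f_0^{-1}-f^{-1}\|_{C^1}+\|F-f\|_\infty\le1/N$.
\item $F=f_0$ outside $W$, $m(W)\le\nu/N$, and $|DF|\le C_2$ everywhere.
\item $B$ is a finite union of disjoint closed balls. The sets $B_k:=F^k(B)$, $0\le k<N$, are disjoint from each other and from $S_0$, and their union has measure greater than $1-\eta$.
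\item $|D(F^N)|\le C_1$ on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma \ref{le:periods} and (A) give $f_0$, as close to $f$ as we wish, with a tower of height $N$ and measure greater than $1-\eta/2$. Replace the base by a compact subset that avoids $S_0$ together with its first $N$ iterates, then by a small neighbourhood of that subset, and subdivide. We get finitely many arbitrarily small open sets $U_j$ such that
\begin{itemize}
\item the $f_0^k(U_j)$, for all $j$ and $0\le k<N$, are pairwise disjoint and have total measure greater than $1-\eta/2$;
\item each $f_0^k(U_j)$, $0\le k\le N$, lies in one of the sets $O_l$.
\end{itemize}
Choose $x_j\in U_j$ and apply Lemma \ref{le:matrices} to $A_k:=Df_0(f_0^{k-1}(x_j))$. The bound $L$ depends only on $f$. Denote the resulting rotations by $R_{j,k}$.

Whenever $R_{j,k}\ne I$, write $R_{j,k}=e^\Xi$ with $\Xi$ antisymmetric and $\|\Xi\|\le\pi$. Fill most of $f_0^k(U_j)$ with finitely many disjoint closed balls. In such a ball, with centre $0$ and radius $\rho$, put
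$$T(y):=e^{\zeta(|y|/\rho)\Xi}y,$$
where $\zeta$ is a smooth function that equals $1$ on most of $[0,1]$, including a neighbourhood of $0$, and vanishes near $1$. We choose $\zeta$ in terms of $\eta$ and $d$ only, and then the balls, so that $DT=R_{j,k}$ on an open subset of $f_0^k(U_j)$ of relative measure greater than $1-\eta/(4\nu)$.

Let $W$ be the union of all these balls and extend $T$ by the identity. Then $T\in\Diff$, $|DT|\le C(\eta)$, and $m(W)\le\nu\sum_jm(U_j)\le\nu/N$. The map $F:=f_0\circ T$ satisfies (ii), and also (i) if the $U_j$ are small.

Since $T$ preserves each $f_0^k(U_j)$ with $k<N$, we have $F^k(U_j)=f_0^k(U_j)$ for $k\le N$. Since $F$ preserves $m$, there is an open subset of $U_j$, of relative measure greater than $1-\eta/4$, on which $DT(F^k(x))=R_{j,k}$ for all $1\le k<N$. On that subset
$$D(F^N)(x)=A'_NR_{j,N-1}A'_{N-1}\cdots R_{j,1}A'_1,$$
where $A'_k$ is the value of $Df_0$ at a point of $f_0^{k-1}(U_j)$. By uniform continuity, this product has norm at most $C_0+1$ if the $U_j$ were taken small enough. It remains to fill most of these open subsets with disjoint closed balls, whose union is $B$.
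\end{proof}

\section{Choice of the holes and of their permutation}
\label{se:choice}

We fix the objects of Proposition \ref{pr:tower} and an integer $q\ge3$, and we let $r\to0$. The constants $\Lambda_0,\Lambda_1,\Lambda$ and those implicit in $O(r)$ may depend on everything except $r$. Set
$$Z:=M\setminus\bigcup_{k=0}^{N-1}B_k,\qquad\Omega:=M\setminus\bigcup_{k=1}^{N-1}\operatorname{int}B_k,\qquad S:=S_0\cup\bigcup_{k=0}^{N-1}\partial B_k.$$
The holes will be rearranged only in $\Omega$ and within $O(r)$ of it. This set is compact and contains $S$. It is connected, since it is obtained by removing the interiors of disjoint smooth closed balls from $M$ and $d\ge2$. Furthermore,
\begin{equation}
\label{eq:Omega}
m(\Omega)\le\eta+1/N.
\end{equation}

\subsection{Cells}

The \emph{cells} $Q_j$ are the grid cubes of side $r$ contained in $Z$, together with the images under $F^k$, $0\le k<N$, of the grid cubes contained in the interior of $B$. The latter are parametrized through $F^k$. All cells have volume $r^d$ and diameter at most $\Lambda_0r$, and their interiors are disjoint.

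The set $E$ not covered by the cells lies within $\Lambda_0r$ of $S$. Since $S$ is contained in finitely many compact hypersurfaces, a ball of radius $\rho\in[r,1]$ meets $E$ in a set of measure at most $\Lambda_1r\rho^{d-1}$. We share this leftover volume among many cells. For $x\in E$ let $\mathcal N(x)$ be the set of indices $j$ with $\dist(x,Q_j)\le\Lambda r$. If $\Lambda$ is large, then $\#\mathcal N(x)\ge c'\Lambda^d$, where $c'>0$ depends only on $(M,m)$. Define
$$c_j(x):=\begin{cases}1&\text{if }x\in\operatorname{int}Q_j,\\1/\#\mathcal N(x)&\text{if }x\in E\text{ and }j\in\mathcal N(x),\\0&\text{otherwise.}\end{cases}$$
Then $\sum_jc_j=1$ almost everywhere, and we can fix $\Lambda$ so large that
$$1\le r^{-d}\int c_j\dd m\le1+\frac{\Lambda_1(\Lambda+\Lambda_0)^{d-1}}{c'\Lambda^d}\le1+\frac1q.$$

Because $F$ preserves $m$, the matrix
$$a_{ij}:=(q-1)\,r^{-d}\int c_i(x)\,c_j(F(x))\dd m(x)$$
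satisfies the hypotheses of (D). We obtain integers $n_{ij}\ge0$, which vanish when $a_{ij}=0$, such that
\begin{equation}
\label{eq:circ}
k_i:=\sum_jn_{ij}=\sum_jn_{ji}\in\{q-1,q\}.
\end{equation}
This step replaces the marriage theorem in the argument of Lax.

\subsection{Active cells}

A cell is \emph{special} if it is within $\Lambda r$ of $E$. It is \emph{active} if it is special or contained in $\Omega$. If $Q_j$ is not active, it lies in a level $B_k$ with $k\ge1$, and $c_j$ is the indicator of its interior. Hence
\begin{equation}
\label{eq:inactive}
Q_j\text{ not active and }n_{ij}>0\quad\Longrightarrow\quad Q_j=F(Q_i).
\end{equation}

For an active cell, let $\widehat Q_j$ be its closed $(\Lambda+\Lambda_0)r$-neighbourhood if it is special, and the cell itself otherwise. Two active cells are \emph{adjacent} if these sets intersect. The closed sets $\widehat Q_j$ cover the connected set $\Omega$, and each of them meets $\Omega$. Therefore \emph{the graph of the active cells is connected}.

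\subsection{Merging the cycles}

\begin{proposition}
\label{pr:choice}
For small $r$ there are a packing $(\beta_i)_{i\in I}$, a permutation $\sigma$ of $I$, and numbers $K_i$ that make
$$\varphi_i:=F\circ\beta_i,\qquad\psi_i:=\beta_{\sigma(i)}$$
a rearrangement at scale $r$, with the following properties.
\begin{enumerate}[(i)]
\item The permutation $\sigma$ has one cycle or, if we prefer, two cycles whose lengths differ by one.
\item The boxes have total measure at least $1-1/q-O(r)$.
\item $\max_iK_i$ is bounded as $r\to0$.
\item Every $x\notin S\cup F(S)$ has a neighbourhood such that, for small $r$ and all $i$ with $\varphi_i(0)$ in that neighbourhood,
\begin{align*}
&\varphi_i=\psi_i&&\text{if }x\notin\Omega,\\
&K_i\le C_3(f,q)&&\text{if }x\in\Omega\setminus F(W),\\
&K_i\le C_4(f,q,\eta)&&\text{if }x\in\Omega.
\end{align*}
\end{enumerate}
The constants $C_3$ and $C_4$ do not depend on $N$.
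\end{proposition}

\begin{proof}
\emph{One cycle.} Cut each cell into $q$ equal slabs along its first coordinate, and keep the first $k_j$ slabs of $Q_j$. These are the boxes, and (ii) holds since $m(E)=O(r)$. By \eqref{eq:circ} there is a permutation $\sigma_0$ that sends $n_{ij}$ boxes of $Q_i$ to boxes of $Q_j$. By \eqref{eq:inactive} we may require that, when $Q_j$ is not active, its $l$-th slab comes from the $l$-th slab of $F^{-1}(Q_j)$.

Call a box active if its cell is, and call two active boxes adjacent if their cells are equal or adjacent. The predecessor of a box that is not active lies one level lower in the tower. Hence every cycle of $\sigma_0$ contains an active box.

We now merge the cycles, adapting the argument of \cite{Alp76}. Take a rooted spanning tree of the graph of the active boxes. A vertex together with its children will be called a star. The stars of the vertices of even depth are disjoint, and so are those of the vertices of odd depth. Go through the former and then through the latter. In each star, choose one box from each cycle of the current permutation that meets the star, and compose on the left with a cyclic permutation of the chosen boxes. This joins those cycles into one and leaves the others unchanged.

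The outcome is a single cycle $\sigma$. If $\sigma_0(i)$ is not active then $\sigma(i)=\sigma_0(i)$. Otherwise, $\sigma(i)$ is active and at most four edges away from $\sigma_0(i)$.

\emph{Two cycles.} Cut each cell into two groups of $q$ slabs, and define $\sigma_0$ as above in each group. In the second group choose a box $i_*$ contained in $Z$. It is active, and so is $\sigma_0(i_*)$, by \eqref{eq:inactive}. Take a simple path $i_0=\sigma_0(i_*),i_1,\dots,i_l=i_*$ of active boxes of that group, and compose $\sigma_0$ on the left with the cycle
$$i_l\mapsto i_{l-1}\mapsto\dots\mapsto i_0\mapsto i_l.$$
Then $i_*$ becomes a fixed point, which we discard, and every other image has moved by at most one edge. The graph of the second group is still connected, since $q-1\ge2$. Each cycle still contains an active box. Merging the cycles within each group gives (i).

\emph{The constants.} If $n_{ij}>0$ then $F(Q_i)$ and $Q_j$ are at distance $O(r)$, and so are any two adjacent cells. The maps $F^k$, $k\le N$, are smooth and do not depend on $r$. This proves (iii).

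Let $x\notin S\cup F(S)$ and $y:=F^{-1}(x)$. For small $r$, no cell near $x$ or near $y$ is special. If $x\notin\Omega$, the cells near $x$ are not active, and $\varphi_i=\psi_i$ by construction.

If $x\in\Omega$, the cells near $x$ are grid cubes, and $y$ lies in $Z$ or in the interior of $B_{N-1}$. In the first case $\varphi_i$ is the image of a slab of a grid cube under $F$. Near $y$, $|DF|$ is bounded in terms of $f$ if $y\notin W$, and by $C_2$ in any event. In the second case $\varphi_i$ is the image of such a slab under $F^N|_B$, whose gradient is bounded by $C_1$. These bounds also control the inverse gradients, since the volume is preserved. The second derivatives of $\varphi_i$ are $O(r^2)$, hence less than $r$ for small $r$. Finally, the image under $F$ of the cell of $\beta_i$ meets the cell of $\beta_{\sigma_0(i)}$, and the latter is joined to the cell of $\psi_i$ in at most five steps between touching grid cubes. This proves (iv).
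\end{proof}

\section{Existence of perturbations permuting the holes cyclically}

We can now state the Sobolev version of the theorem of Lax announced in Section \ref{se:introLax}.

\begin{mainthm}
\label{th:Lax}
Let $f\in\Diff$, $1\le p<\infty$ and $0<\eps<1$. There exist $g\in\Diff$ and disjoint smoothly embedded closed cubes $H_1,\dots,H_n\subset M$, of equal volume, such that
\begin{itemize}
\item $d_p(f,g)<\eps$, and $g=f$ near $\partial M$;
\item each $H_i$ has diameter less than $\eps$, and $m(\bigcup_iH_i)>1-\eps$;
\item $g$ permutes the sets $H_i$ in a single cycle.
\end{itemize}
The same holds with two cycles whose lengths differ by one in place of the single cycle.
\end{mainthm}

\begin{xrem}
The range of exponents is sharp. Every diffeomorphism that is $W^{1,\infty}$-close to a hyperbolic automorphism of a torus is expansive with a uniform constant. It cannot permute a family of small cubes.
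\end{xrem}

\begin{proof}[Proof of Theorem \ref{th:Lax}]
Fix $q$ and $\kappa$ with $\kappa^d(1-1/q)>1-\eps$. For $\eta$ and $N$ to be chosen, apply Propositions \ref{pr:tower} and \ref{pr:choice}. For small $r$, let $h_r$ be given by Theorem \ref{th:flow} and set
$$g_r:=h_r\circ F,\qquad H_i:=\beta_i(\kappa Q).$$
Then $g_r(H_i)=H_{\sigma(i)}$ and $g_r=f$ near $\partial M$. The holes have the required diameter and total measure when $r$ is small. The uniform distance from $g_r$ to $f$ is at most $1/N+O(r)$. Since $f^{-1}$ is Lipschitz, the uniform distance between the inverses is at most $C(f)/N+O(r)$.

It remains to estimate the gradients. By Proposition \ref{pr:choice}(iii), $\|Dg_r\|_\infty$ stays bounded as $r\to0$, and the range $\Phi(K)r$ in \eqref{eq:Ix} tends to zero. Let $y$ be outside the null set $S\cup F^{-1}(S)$. Theorem \ref{th:flow} and Proposition \ref{pr:choice}(iv), applied at $x=F(y)$, show that for small $r$
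\begin{align*}
&g_r=f_0\text{ near }y&&\text{if }y\notin W\cup F^{-1}(\Omega),\\
&|Dg_r(y)|\le C(f,\eps)&&\text{if }y\notin W,\\
&|Dg_r(y)|\le C(f,\eps,\eta)&&\text{in all cases.}
\end{align*}
By the reverse Fatou lemma, \eqref{eq:Omega} and Proposition \ref{pr:tower}(ii),
\begin{equation}
\label{eq:cost}
\limsup_{r\to0}\int_M|Dg_r-Df_0|^p\dd m\le C(f,\eps)^p\Big(\eta+\frac1N\Big)+C(f,\eps,\eta)^p\,\frac\nu N.
\end{equation}

For the inverses, change variables by $x=g_r(y)$. The difference $D(g_r^{-1})-D(f_0^{-1})$ vanishes at $g_r(y)$ if $g_r=f_0$ near $y$. Its norm is always at most $C(f)+C|Dg_r(y)|^{d-1}$, because $g_r$ preserves $m$. Thus \eqref{eq:cost} also holds for the inverses, with other constants that depend on the same quantities.

Recall that $f_0$ and $f_0^{-1}$ are within $1/N$ of $f$ and $f^{-1}$ in $C^1$. Choosing first $\eta$ small, then $N$ large, and finally $r$ small, we obtain $d_p(f,g_r)<\eps$.
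\end{proof}

\section{Ergodic properties of the generic map}

\begin{mainthm}
\label{th:generic}
Let $M$ be a compact connected smooth manifold of dimension $d\ge2$, with or without boundary, and let $m$ be a probability measure with a smooth positive density. Let $1\le p<\infty$ and $0<\alpha<1$. Both in $\mathcal G^p$ and in $\mathcal H^\alpha$, the generic map is
\begin{itemize}
\item ergodic;
\item weakly mixing;
\item rigid;
\item of rank one.
\end{itemize}
\end{mainthm}

\begin{remarks}
\begin{enumerate}
\item It follows that almost every orbit of the generic map is dense. By the standard properties of rigid maps and of maps of rank one (see \cite{Fer97}), the generic map also has zero entropy and simple singular spectrum, and is not mixing. In particular, the positive metric entropy of a hyperbolic automorphism of a torus can be destroyed by an arbitrarily small perturbation in $W^{1,p}$.
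\item The proof applies without change if the gradients of the inverses are omitted from $d_p$. Since the perturbations do not affect a neighbourhood of $\partial M$, it also applies to the closure of the diffeomorphisms with given boundary values.
\item Our spaces are closures of smooth maps, whereas \cite{AABT} starts from Lipschitz maps. Which incompressible Sobolev homeomorphisms are limits of smooth ones is a separate question (see \cite[Open problem 5]{Hen25}), and no claim is made here about maps outside $\mathcal G^p$ and $\mathcal H^\alpha$. No claim is made either about generic ergodicity in the $C^1$ topology.
\end{enumerate}
\end{remarks}

\begin{proof}[Proof of Theorem \ref{th:generic}]
The argument is the method of periodic approximations of Katok \& Stepin \cite{KS67}. Let $\mathcal X$ be either of the two spaces. By Morrey's inequality, $d_p$ dominates the distance of $\mathcal H^\alpha$, up to a constant, when $p>d/(1-\alpha)$. Hence the maps $g$ of Theorem \ref{th:Lax} are dense in $\mathcal X$, for each fixed bound $\eps$ on the diameter of the holes and on the measure of their complement, and for each of the two cycle structures.

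Given such a $g$, with holes $H_1,\dots,H_n$, and given $u\in\mathcal X$, let $Y(u)$ be the set of points $x$ such that $u^t(x)$ and $g^t(x)$ lie in the same hole for each $t=0,\dots,n$. The function $u\mapsto m(Y(u))$ is continuous. Indeed, indicator functions are $L^1$ limits of continuous functions, and all the maps preserve $m$. The condition
\begin{equation}
\label{eq:open}
m(Y(u))>1-\eps
\end{equation}
therefore defines an open neighbourhood of $g$. For each $\eps=1/k$ and each cycle structure, the union of these neighbourhoods is open and dense. Let $u$ belong to all of these countably many unions. We check the four properties, using a single cycle for the first three that we treat.

\emph{Ergodicity.} The holes have equal volume, and a point of $Y(u)$ visits each of them once in $n$ steps. If $\xi$ is a Lipschitz function, \eqref{eq:open} gives
$$\Big\|\frac1n\sum_{t=0}^{n-1}\xi\circ u^t-\int\xi\dd m\Big\|_{L^1}\le C(\xi)\,\eps.$$
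The conditional expectation with respect to the $u$-invariant sets is a contraction of $L^1$, and it takes the same value at $\xi$ and at its time averages. Letting $\eps\to0$, we see that this value is constant. Lipschitz functions are dense in $L^1$, so $u$ is ergodic.

\emph{Rigidity.} On $Y(u)$ we have $\dist(u^n(x),x)<\eps$. Moreover $n\to\infty$ as $\eps\to0$, since the holes are small and nearly fill $M$.

\emph{Rank one.} Some hole $H_i$ satisfies $m(H_i\cap Y(u))>(1-\eps)/n$. The sets $u^t(H_i\cap Y(u))$, $0\le t<n$, lie in different holes. They form a tower of measure greater than $1-\eps$ whose levels have diameter less than $\eps$. By the regularity of $m$, unions of such levels approximate every measurable set as $\eps\to0$.

\emph{Weak mixing.} Suppose that $\xi\circ u=\mu\xi$ with $\xi\ne0$. By ergodicity we may assume that $|\xi|=1$ almost everywhere. We now use two cycles, of lengths $l$ and $l+1$. For small $\eps$, each of them contains a part of $Y(u)$ of measure at least $1/3$. Thus, for $t=l$ and for $t=l+1$, we have $\dist(u^t(x),x)<\eps$ on a set of measure at least $1/3$. Integrating $|\xi\circ u^t-\xi|=|\mu^t-1|$ over that set gives, for every Lipschitz function $\xi'$,
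$$\tfrac13|\mu^t-1|\le2\|\xi-\xi'\|_{L^1}+\eps\operatorname{Lip}(\xi').$$
The right-hand side is as small as we wish if we choose first $\xi'$ and then $\eps$. Since $|\mu-1|\le|\mu^{l+1}-1|+|\mu^l-1|$, we conclude that $\mu=1$. By ergodicity, $\xi$ is constant.
\end{proof}

\end{document}
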